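# Hopf algebras of polynomial growth and the Brown–Goodearl conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Hopf algebra of finite Gelfand–Kirillov dimension is Artin–Schelter Gorenstein whenever it has a locally finite algebra filtration with noetherian associated graded ring. If it also has finite global dimension, then it and all its Hopf–Galois objects are twisted Calabi–Yau. Without any filtration hypothesis, we prove that every noetherian Hopf algebra of finite Gelfand–Kirillov dimension has a quasi-Frobenius classical quotient ring, is flat over its coideal subalgebras, and is faithfully flat over its Hopf subalgebras.

## 1. Introduction

The base field $k$ is arbitrary. A noetherian augmented algebra $H$ is *AS-Gorenstein of dimension $d$* if, on each side, $H$ has injective dimension $d$, the space $\operatorname{Ext}^d_H(k,H)$ is one-dimensional, and $\operatorname{Ext}^i_H(k,H)=0$ for $i\ne d$.

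Yu [Yu] proved that the Galois objects of a twisted Calabi–Yau Hopf algebra with bijective antipode are twisted Calabi–Yau. That theorem, like the duality theory of Brown and Zhang [BZ] on which it builds, takes the AS-Gorenstein property as an input. The Brown–Goodearl conjecture [BG] predicts that every noetherian Hopf algebra has this property.

### Previous results

Brown's report [Br] surveys the conjecture. Apart from explicit families, such as polycyclic group algebras and the standard quantum groups, the main known cases are the following.

* Noetherian PI Hopf algebras, by Wu and Zhang [WZ]. Huang, Tang, Wang and Zhang [HTWZ] removed the affineness hypothesis.
* Hopf algebras with a filtration such that $\operatorname{gr}H$ is connected and noetherian, *and every non-simple graded prime factor of $\operatorname{gr}H$ has a nonzero homogeneous normal element of positive degree*, by Lu, Wu and Zhang [LWZ].
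* Hopf algebras of finite GK-dimension over an algebraically closed field of characteristic zero that are connected as coalgebras [Zh] or connected graded as algebras [BGZ].

For braided Hopf algebras there are corresponding results under PI hypotheses [CDX].

Skryabin [Sk] obtained quasi-Frobenius quotient rings, and flatness over noetherian coideal subalgebras, for residually finite-dimensional noetherian Hopf algebras. Flatness over all coideal subalgebras is known in the noetherian PI case [HTWZ, Corollary 3.3]. Zhao and Zhou [ZZ] recently proved that noetherian Hopf algebras are GK-homogeneous, a property closely related to the existence of an artinian quotient ring.

We use two recent theorems. A noetherian Hopf algebra has bijective antipode [Sc, Theorem 6.1], and it is affine if its GK-dimension is finite [HTWZ, Corollary 0.3].

### New results

Let $C\ni1$ be a finite-dimensional generating subspace of an algebra $H$, and put $B_r=C^r$. The following condition says that solvable linear systems have solutions of linearly bounded degree. It does not depend on $C$.

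> **(L)** For each homomorphism $\varphi:H^p\to H^q$ of free left modules there is an integer $a$ such that $\operatorname{im}\varphi\cap B_r^{\oplus q}\subseteq\varphi(B_{ar}^{\oplus p})$ for all $r\ge1$.

**Theorem A.** *Let $H$ be a noetherian Hopf algebra of finite GK-dimension. Suppose that $H$ has an exhaustive algebra filtration $\Phi_0\subseteq\Phi_1\subseteq\cdots$ by finite-dimensional subspaces with $\operatorname{gr}H$ left noetherian or, more generally, that $H$ satisfies* (L). *Then $H$ is AS-Gorenstein of dimension at most $\operatorname{GKdim}H$.*

The filtration need not respect the coproduct. The theorem removes the hypothesis on normal elements from the AS-Gorenstein theorem of [LWZ], and it assumes no other form of commutativity.

**Corollary B.**

1. *If $H$ is as in Theorem A and has finite global dimension $d$, then $H$ and all its Galois objects are twisted Calabi–Yau of dimension $d$.*
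2. *Let $R$ be a connected graded Hopf algebra in the category of Yetter–Drinfeld modules over any group, for example a Nichols algebra. If $R$ is noetherian of finite GK-dimension, then $R$ is AS-Gorenstein.*

**Theorem C.** *Let $H$ be any noetherian Hopf algebra of finite GK-dimension.*

1. *$H$ has a quasi-Frobenius classical quotient ring. In particular, $H$ is semiprime if its global dimension is finite.*
2. *On both sides, $H$ is flat over every left or right coideal subalgebra and faithfully flat over every Hopf subalgebra. In particular, all Hopf subalgebras of $H$ are noetherian.*

We do not prove the full conjecture. Theorem A needs finite GK-dimension and (L), and it does not address the Auslander condition. I know no noetherian Hopf algebra of finite GK-dimension for which (L) fails.

### Method

We tile a large part of a free module $X$ by copies of a ball of radius $r$. The boundaries of the tiles occupy a proportion $O(1/r)$. In $X^{\otimes n}$ the $n$ tilings are independent, and an $n$-cocycle can be pushed onto their common boundary, which occupies a proportion $O(r^{-n})$. A dimension count then kills $\operatorname{Ext}^n$ for $n>\operatorname{GKdim}H$. Counting tiles instead of boundaries shows that every $\operatorname{Ext}^n_H(k,H)$ is finite-dimensional.

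The geometric models are Ornstein–Weiss tilings [OW], bounds on asymptotic dimension by growth [Pa], and the use of doubling by Colding–Minicozzi and Kleiner [Kl]. Lemma 2.2 is related to Bartholdi's rounding theorem for cocommutative Hopf algebras [Ba] and to the estimates on coideals in [ZZ].

### Conventions

From now on $H$ is a noetherian Hopf algebra of finite GK-dimension. Modules are left modules unless stated otherwise, tensor products carry the diagonal action, and Sweedler sums are implicit.

Choose $C$ to be a subcoalgebra, so that every $B_r$ is one. Put $\gamma(r)=\dim B_r$, and fix an integer $\sigma\ge1$ with $S^{\pm1}(B_r)\subseteq B_{\sigma r}$ for all $r$.

Fix $\beta>\operatorname{GKdim}H$. Since $\gamma(t)/t^\beta\to0$, there is an infinite set $\mathcal R$ of positive integers $r$ such that
$$\gamma(t)\le (t/r)^\beta\gamma(r)\qquad\text{for all }t\ge r.\tag{1}$$
In particular, $\gamma(r+u)/\gamma(r)\to1$ along $\mathcal R$ for each fixed $u\ge0$.

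For any module $Y$, the modules $H\otimes Y$ and $Y\otimes H$ are free on $1\otimes Y$ and $Y\otimes1$ respectively. Explicitly,
$$h\otimes y=h_{(1)}\bigl(1\otimes S(h_{(2)})y\bigr),\qquad y\otimes h=h_{(2)}\bigl(S^{-1}(h_{(1)})y\otimes1\bigr).\tag{2}$$

## 2. Tilings

We use the basic theorem on noncommutative rank; see [IQS, Theorem 1.5].

> If a subspace $\mathcal B\subseteq M_n(k)$ satisfies $\dim\mathcal BU\ge\dim U$ for all subspaces $U\subseteq k^n$, then $\mathcal B\otimes M_e(k)$ contains an invertible matrix for some $e$.

The reference covers all sufficiently large fields. The case of a finite field follows. Indeed, over $\bar k$ the supermodular function $\dim U-\dim\mathcal BU$ has a unique largest maximizer, which is Galois stable and hence defined over $k$. So the hypothesis persists over $\bar k$. We obtain an invertible matrix over a finite extension of $k$, and we embed that extension in a matrix algebra over $k$.

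**Lemma 2.1.** *Let $W,B\subseteq H$ be finite-dimensional subspaces, and let $\lambda>0$ be rational. Suppose that $\dim UB\ge\lambda\dim U$ for all subspaces $U\subseteq W$. Then there is a $p\times q$ matrix over $B$, with $p/q=\lambda$, such that right multiplication by it is an injection $W^{\oplus p}\to (WB)^{\oplus q}$.*

*Proof.* Write $\lambda=p/q$. Let $\mathcal B$ be the space of maps $W^{\oplus p}\to(WB)^{\oplus q}$ given by matrices over $B$. If the coordinates of the elements of a subspace $U_1\subseteq W^{\oplus p}$ span $U$, then $\mathcal BU_1=(UB)^{\oplus q}$ has dimension at least $p\dim U\ge\dim U_1$.

Add a summand to the source to equalize the dimensions, and allow arbitrary maps on that summand. The theorem above applies. Restricting the resulting invertible map gives a suitable matrix of size $pe\times qe$. ∎

A *right coideal* is a subspace $W$ with $\Delta W\subseteq W\otimes H$.

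**Lemma 2.2.** *Let $W\neq0$ and $B\ni 1$ be finite-dimensional right coideals. The minimum $\lambda$ of $\dim UB/\dim U$ over nonzero subspaces $U\subseteq W$ is attained at a right coideal.*

*Proof.* Let $U$ attain the minimum, and let $\Theta:W^{\oplus p}\to(WB)^{\oplus q}$ be the injection from Lemma 2.1.

Regard $H\otimes H$ as a right $H$-module through the second factor. It has the automorphism $x\otimes y\mapsto x_{(1)}\otimes x_{(2)}y$, with inverse $x\otimes y\mapsto x_{(1)}\otimes S(x_{(2)})y$. So for each subspace $V\subseteq H$, the module $\widetilde V=\Delta(V)(1\otimes H)$ is a free direct summand of rank $\dim V$. If $V$ is a right coideal, then $\widetilde V=V\otimes H$. Hence
$$\widetilde U\,(B\otimes1)=\Delta(U)(B\otimes H)=\Delta(U)\Delta(B)(1\otimes H)=\widetilde{UB}.\tag{3}$$
Thus $\Theta\otimes1$ restricts to a split injection $\widetilde U^{\oplus p}\to\widetilde{UB}^{\oplus q}$. These free modules have the same finite rank and $H$ is noetherian, so this map is bijective.

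Let $U'$ be the least subspace with $\widetilde U\subseteq U'\otimes H$. It is the right coideal generated by $U$, so $0\neq U'\subseteq W$. By (3), the corresponding subspace for $\widetilde{UB}$ is $U'B$. Applying linear functionals to the second tensor factor of our bijection gives $\Theta(U'^{\oplus p})=(U'B)^{\oplus q}$. Therefore $\dim U'B/\dim U'=p/q=\lambda$. ∎

**Proposition 2.3 (tiling).** *Let $W\ne0$ be a finite-dimensional right coideal. There is an integer $u$ with the following property. For every $L$ there are $q\ge1$ and a subspace $A_0\subseteq H^q$ such that the multiplication map $W\otimes A_0\to H^q$ is injective and*
$$WA_0\subseteq B_{L+u}^{\oplus q},\qquad \dim WA_0\ge q\gamma(L).$$

*Proof.* Choose $w$ with $W\subseteq B_w$. Put $B=B_{L+\sigma w}$ and $u=w+\sigma w$. Let $U$ be a right coideal attaining the minimum $\lambda$ in Lemma 2.2.

Being a nonzero right coideal, $U$ contains an element $x$ with $\varepsilon(x)=1$. For $b\in B_L$ we have $b=x_{(1)}S(x_{(2)})b\in UB$. Hence $\lambda\ge\gamma(L)/\dim W$.

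Let $A_0$ be the span of the rows of the matrix in Lemma 2.1. Then $\dim WA_0=p\dim W=q\lambda\dim W\ge q\gamma(L)$. ∎

For a module $X$, let $P_X$ be $H\otimes X$ with $H$ acting *on the first factor only*. Let $\pi:P_X\to X$ be the action map.

**Lemma 2.4.** *Let $\ell\geq1$, $r\in\mathcal R$ and $T\ge0$. There exist:*

* *a module $X$ with finite-dimensional subspaces $X_0\subseteq X_1\subseteq\cdots$ such that $B_tX_v\subseteq X_{t+v}$ and $N:=\dim X_0>0$;*
* *a linear map $s:X\to B_{r+\ell}\otimes X\subseteq P_X$ with $\pi s=1$;*
* *subspaces $Z,A\subseteq X$,*

*with the following properties.*

(a) *$s(hx)=h\,s(x)$ for $h\in B_\ell$ and $x\in Z$, and $\dim X_T/(X_T\cap Z)\le(\beta\ell+1)N/r$.*

(b) *$s(X_T)\subseteq B_{r+\ell}\otimes A$, and $\dim A\le3N/\gamma(r)$.*

*Proof.* Apply Proposition 2.3 to $W=B_{r+\ell}$, enlarging $u$ so that $u\ge T$. Put $\eta=1/(r\gamma(r))$, and choose $L\in\mathcal R$ with $\gamma(L+u)\le(1+\eta)\gamma(L)$. Let $X=H^q$ and $X_v=B_{L+v}^{\oplus q}$. Then
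$$N\le\dim WA_0\le\dim X_u\le(1+\eta)N.$$

Choose a vector space complement $X'$ to $WA_0$ in $X$. Set $s(wa)=w\otimes a$ for $w\in W$ and $a\in A_0$, and set $s(x)=1\otimes x$ for $x\in X'$. Then (b) holds with $A=A_0+(X'\cap X_u)$.

For (a), take $Z=B_rA_0$. By (1),
$$\dim Z\ge N\gamma(r)/\gamma(r+\ell)\ge N(1+\ell/r)^{-\beta}\ge N(1-\beta\ell/r).$$
So $Z$ has codimension at most $(\beta\ell+1)N/r$ in $X_u$. ∎

## 3. Homotopies and a counting inequality

Let $M$ be a finitely generated module. Choose a free resolution with terms $F_i=H\otimes V_i$, where $V_i$ is a finite-dimensional space of free generators. Write $(F,\partial)$ for the augmented complex, with $F_{-1}=M$. Fix a $k$-linear contraction $c$ of $F$, so that $\partial c+c\partial=1$.

Let $Y$ be a module and $i\ge0$. By (2), $F_i\otimes Y$ is free on $V_i\otimes Y$, and $B_t(V_i\otimes Y)=B_tV_i\otimes Y$. We say that an $H$-linear map $F_i\otimes Y\to F_j\otimes Y$ has *degree at most $D$* if it sends $V_i\otimes Y$ into $B_DV_j\otimes Y$.

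Call a chain endomorphism $f$ of $F\otimes Y$ *admissible* if $f=1-\partial\theta-\theta\partial$, where $\theta_{-1}=0$ and each $\theta_i:F_i\otimes Y\to F_{i+1}\otimes Y$ with $i\ge0$ is $H$-linear of finite degree.

**Lemma 3.1 (counting).** *Let $f$ be admissible, with $f_n$ of degree at most $D$. Let $E$ be a space of cocycles $F_n\to H$ that maps injectively to $\operatorname{Ext}^n_H(M,H)$ and satisfies $E(V_n)\subseteq B_t$. Suppose that finite-dimensional subspaces $Y',Y''\subseteq Y$ and $G\subseteq B_DV_n\otimes Y$ satisfy*
$$S^2(B_{D+t})Y'\subseteq Y'',\qquad f_n(V_n\otimes Y'')\subseteq HG.$$
*Then $\dim E\cdot\dim Y'\le\gamma(D+t)\dim G$.*

*Proof.* Give $Y^*$ the action $(h\lambda)(y)=\lambda(S(h)y)$. Evaluation identifies $\operatorname{Hom}_H(F_i,H\otimes Y^*)$ with the space of $H$-linear maps $F_i\otimes Y\to H$ that send $V_i\otimes Y$ into a finite-dimensional subspace. This identification respects differentials.

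For $\lambda\in Y^*$ and $y\in Y$, define
$$\iota_\lambda:H\to H\otimes Y^*,\qquad h\mapsto h(1\otimes\lambda),$$
$$\tau_y:H\otimes Y^*\to H,\qquad h\otimes\lambda\mapsto h_{(1)}\,\lambda(S^2(h_{(2)})y).$$
By (2), $\tau_y$ is the $H$-linear map sending $1\otimes\lambda$ to $\lambda(y)$. Thus $\tau_y\iota_\lambda=\lambda(y)\cdot\mathrm{id}$.

To $\xi=\sum e_j\otimes\lambda_j\in E\otimes Y^*$ associate the cocycle $\hat\xi=\sum\iota_{\lambda_j}e_j$. It maps $V_n\otimes Y$ into $B_t$. It therefore maps both $G$ and $f_n(V_n\otimes Y)$ into $B_{D+t}$.

Suppose that $\hat\xi(G)=0$. Then $\hat\xi f_n$ vanishes on $V_n\otimes Y''$. As a map $F_n\to H\otimes Y^*$, it thus sends $V_n$ into $B_{D+t}\otimes(Y'')^\perp$. Hence $\tau_y(\hat\xi f_n)=0$ for every $y\in Y'$.

On the other hand, $\hat\xi-\hat\xi f_n=(\hat\xi\theta_{n-1})\partial$ is a coboundary with coefficients in $H\otimes Y^*$, because $\theta_{n-1}$ has finite degree. So for $y\in Y'$ the cocycle $\sum\lambda_j(y)e_j=\tau_y\hat\xi$ is a coboundary. It lies in $E$, so it is zero.

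We have shown that the kernel of the map
$$E\otimes Y^*\to\operatorname{Hom}_k(G,B_{D+t}),\qquad \xi\mapsto\hat\xi|_G,$$
is contained in $E\otimes(Y')^\perp$. Comparing codimensions gives the inequality. ∎

### Construction of admissible maps

Fix $n\ge0$. Choose $\ell_0\geq1$ so that the matrix entries of $\partial_1,\dots,\partial_n$ lie in $B_{\ell_0}$, and put $\ell=\sigma\ell_0$. Take the data of Lemma 2.4 for some $r\in\mathcal R$ and $T\ge n\ell$.

*Constants in $O(\cdot)$ may depend on $H,C,F,c,n,\ell,\beta$. They never depend on $r$, $T$, $X$, or the cocycles being counted.*

Given an admissible $f$ on $F\otimes Y$, we construct an admissible $f'$ on $F\otimes Y\otimes X$. We also write $c$ for $c\otimes1_Y$.

For $i\ge0$, define an $H$-linear map on free generators by
$$\tilde s_i:F_i\otimes Y\otimes X\to F_i\otimes Y\otimes P_X,\qquad v\otimes y\otimes x\mapsto v\otimes y\otimes s(x).$$
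Then $(1\otimes\pi)\tilde s_i=1$. Put $\tilde s_{-1}=0$.

For $i\ge-1$, the module $F_i\otimes Y\otimes P_X$ is free on $F_i\otimes Y\otimes(1\otimes X)$. Let $\kappa$ be the $H$-linear map from it to $F_{i+1}\otimes Y\otimes X$ that sends $z\otimes(1\otimes x)$ to $c(z)\otimes x$, for $z\in F_i\otimes Y$. By (2),
$$\kappa\bigl(z\otimes(h\otimes x)\bigr)=h_{(2)}\bigl(c(S^{-1}(h_{(1)})z)\otimes x\bigr).\tag{4}$$
Checking on generators gives $\partial\kappa+\kappa\partial=1\otimes\pi$. Set
$$\theta'=\kappa(f\otimes1)\tilde s,\qquad f'=f\otimes1-\partial\theta'-\theta'\partial.$$

If $f_i$ has degree at most $D$, then (4) gives
$$\theta'_i(V_i\otimes Y\otimes X)\subseteq B_{r+\ell}\,c(B_{\sigma(r+\ell)+D}V_i)\otimes Y\otimes X.\tag{5}$$
So $f'$ is admissible. The identity for $\partial\kappa+\kappa\partial$ yields
$$f'_i=\kappa(f_{i-1}\otimes1)(\partial\tilde s_i-\tilde s_{i-1}\partial)\qquad(i\ge0).\tag{6}$$

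For $1\le i\le n$ and $v\in V_i$, use (2) to write $\partial(v\otimes y)=\sum bz$, with $b\in B_{\ell_0}$ and $z\in V_{i-1}\otimes B_\ell y$. Then (6) becomes
$$f'_i(v\otimes y\otimes x)=\sum b_{(1)}\,\kappa\Bigl(f_{i-1}(z)\otimes\bigl[S(b_{(2)})s(x)-s(S(b_{(2)})x)\bigr]\Bigr).\tag{7}$$

Start with $f^{0}=1$ on $F\otimes k$, and put $f^{j+1}=(f^j)'$. Thus $f^j$ is admissible on $F\otimes X^{\otimes j}$. By (5), the maps $f^j_i$ with $0\le i\le n$ and $j\le n+1$ have degree at most some number $D(r)$ that is *independent of $T$ and $X$*.

We will use that $B_t\,X_v^{\otimes j}\subseteq X_{v+t}^{\otimes j}$, which holds because $B_t$ is a subcoalgebra.

**Proposition 3.2.** *If $E$ is a space of $n$-cocycles as in Lemma 3.1, with $E(V_n)\subseteq B_t$, then for all $r\in\mathcal R$,*
$$\dim E\le O(r^{-n})\,\gamma(D(r)+t).$$

*Proof.* For $0\le j\le n$, let
$$K_j=\{y\in X_{T-j\ell}^{\otimes j}: f^j_j(V_j\otimes y)=0\}.$$
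We claim that $K_j$ has codimension $O(N^j/r^j)$ in $X_{T-j\ell}^{\otimes j}$. This is clear for $j=0$.

For the inductive step, put $u=T-(j+1)\ell$. The space
$$K'=\{y\in X_u^{\otimes j}:B_\ell y\subseteq K_j\}$$
has codimension at most $\gamma(\ell)\operatorname{codim}K_j$ in $X_u^{\otimes j}$. The right side of (7) vanishes if $y\in K'$. By Lemma 2.4(a), it also vanishes if $x\in Z$. Hence $X_u^{\otimes(j+1)}/K_{j+1}$ is a quotient of
$$(X_u^{\otimes j}/K')\otimes\bigl(X_u/(X_u\cap Z)\bigr).$$
This space has dimension $O(N^{j+1}/r^{j+1})$, which proves the claim.

Now take $T=n\ell+\sigma^2(D(r)+t)$. Apply Lemma 3.1 to $f^n$ with
$$Y'=X_0^{\otimes n},\qquad Y''=X_{T-n\ell}^{\otimes n},\qquad G=f^n_n(V_n\otimes Y'').$$
Since $\dim Y'=N^n$ and $\dim G=O(N^n/r^n)$, the result follows. ∎

## 4. Proof of Theorem A

### Step 1. A noetherian filtration gives (L)

Suppose that $\operatorname{gr}_\Phi H$ is left noetherian. It is then generated by $\Phi_0$ and finitely many homogeneous elements of positive degree. Hence, for some $a$, we have $\Phi_r\subseteq B_{ar}$ and $B_r\subseteq\Phi_{ar}$ for all $r\ge1$.

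Given $\varphi:H^p\to H^q$, give $J=\operatorname{im}\varphi$ the filtration induced from $H^q$. Choose $j_1,\dots,j_m\in J$ whose symbols generate $\operatorname{gr}J$. Induction on $r$ shows that $J\cap\Phi_r^{\oplus q}\subseteq\sum_i\Phi_rj_i$. Choosing preimages of the $j_i$ proves (L).

Assume (L) from now on. For each resolution $F$ we can choose the contraction so that
$$c(B_tV_i)\subseteq B_{a_it}V_{i+1}\qquad(i\ge0,\ t\ge1)\tag{8}$$
for some constants $a_i$. To do so, first choose a linear section $c_{-1}:M\to F_0$ that sends $\partial(B_tV_0)$ into $B_tV_0$ for every $t$. Next, using (L) and bases adapted to the filtrations, choose linear sections $\psi_i:\ker\partial_i\to F_{i+1}$ that increase degrees at most linearly. Put $c_i=\psi_i(1-c_{i-1}\partial)$.

By (5) and (8), we may now take $D(r)=O(r)$.

### Step 2. The injective dimension is finite

Let $M$ be finitely generated, and let $n>\operatorname{GKdim}H$. Suppose that a cocycle $e$ represents a nonzero class in $\operatorname{Ext}^n_H(M,H)$. For large $r\in\mathcal R$ we have $e(V_n)\subseteq B_r$. Proposition 3.2, with $E=ke$ and $t=r$, gives
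$$1\le O(r^{-n})\,\gamma(O(r)).$$
The right side tends to zero, a contradiction.

So $H$ has left injective dimension at most $\operatorname{GKdim}H$. The same holds on the right, since $S$ is an anti-automorphism.

### Step 3. Each $\operatorname{Ext}^n_H(k,H)$ is finite-dimensional

Take $M=k$ and fix $n$. We claim that for $0\le j\le n$ there is a subspace $G_j\subseteq B_{O(r)}V_j\otimes X^{\otimes(j+1)}$ such that
$$\dim G_j=O\bigl(N^{j+1}/\gamma(r)\bigr),\qquad f^{j+1}_j\bigl(V_j\otimes X_{T-j\ell}^{\otimes(j+1)}\bigr)\subseteq B_{O(r)}G_j.\tag{9}$$

For $j=0$, equation (6) gives $f^1_0(v\otimes x)=\kappa(\partial v\otimes s(x))$. By (4) and Lemma 2.4(b), we can take $G_0=c(k)\otimes A$.

For $j\ge1$, apply (7) with $f=f^j$, $i=j$, $y\in X_{T-j\ell}^{\otimes j}$ and $x\in X_{T-j\ell}$. By induction, the elements $f^j_{j-1}(z)$ lie in $B_{O(r)}G_{j-1}$. The expression in square brackets lies in $B_{r+2\ell}\otimes A$. By (4), the inclusion in (9) therefore holds for
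$$G_j=c(B_{ar}G_{j-1})\otimes A,$$
with a suitable constant $a$. By (8), this space lies in $B_{O(r)}V_j\otimes X^{\otimes(j+1)}$. By (1),
$$\dim G_j\le\gamma(ar)\cdot\dim G_{j-1}\cdot\frac{3N}{\gamma(r)}\le3a^\beta N\dim G_{j-1}.$$
This proves the claim.

Let $E$ be any finite-dimensional space of cocycles that injects into $\operatorname{Ext}^n_H(k,H)$. Choose $r\in\mathcal R$ with $E(V_n)\subseteq B_r$. Let $D=O(r)$ bound the degrees of $f^{n+1}_n$ and of $G_n$, and take $T=n\ell+\sigma^2(D+r)$. Apply Lemma 3.1 to $f^{n+1}$ with
$$Y'=X_0^{\otimes(n+1)},\qquad Y''=X_{T-n\ell}^{\otimes(n+1)},\qquad G=G_n.$$
Using (1) again, we obtain
$$\dim E\le O(1)\,\gamma(D+r)/\gamma(r)=O(1).$$
The bound is independent of $E$. Hence $\operatorname{Ext}^n_H(k,H)$ is finite-dimensional.

### Step 4. The AS condition

This step follows the method of [BZ, Lemma 3.2]. Put $e_i=\dim\operatorname{Ext}^i_H(k,H)$. Because $S$ is an anti-automorphism, these numbers are the same on both sides.

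For a finite-dimensional module $V$ we have $\operatorname{Ext}^i_H(V,H)\cong\operatorname{Ext}^i_H(k,H\otimes V^*)$. By (2), this space has dimension $e_i\dim V$. The same dimension formula holds for right modules.

By Step 2 there is a convergent biduality spectral sequence
$$E_2^{p,-q}=\operatorname{Ext}^p_{H^{\mathrm{op}}}(\operatorname{Ext}^q_H(k,H),H),$$
whose abutment is $k$, concentrated in total degree zero. Here $\dim E_2^{p,-q}=e_pe_q$, so some $e_i$ is nonzero. Let $a$ and $d$ be the least and greatest such indices. No nonzero differential enters or leaves the position $(a,-d)$. Hence $a=d$ and $e_d=1$.

It remains to show that the injective dimension is $d$. Dualize a resolution of the right module $k$ by finitely generated free modules, and take the cokernel of the map into the $d$-th term. This is a left module $M'$ of projective dimension at most $d$. It contains the one-dimensional module $V=\operatorname{Ext}^d_{H^{\mathrm{op}}}(k,H)$.

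For any module $Y$, the module $V\otimes Y$ embeds in $M'\otimes Y$, which has projective dimension at most $d$ by (2). Since $V\otimes-$ is an autoequivalence, every module embeds in one of projective dimension at most $d$. In particular, the injective module $H^*$ has projective dimension at most $d$. So for every finitely generated right module $M$ and every $i>d$,
$$\operatorname{Ext}^i_{H^{\mathrm{op}}}(M,H)^*\cong\operatorname{Tor}_i^H(M,H^*)=0.$$
Thus $H$ has injective dimension $d$ on the right, and hence on both sides. ∎

## 5. Proof of Corollary B

**(1)** A noetherian AS-Gorenstein Hopf algebra with bijective antipode and finite global dimension $d$ is twisted Calabi–Yau of dimension $d$ [BZ]. By [Yu], so are its Galois objects.

**(2)** Since $R$ is noetherian, it is generated by a finite-dimensional Yetter–Drinfeld submodule $R_1\oplus\dots\oplus R_b$. The support of this submodule in the group is finite and stable under conjugation. So the support generates a subgroup $\Gamma$ whose centre has finite index, say $\nu$. By Schur's theorem $[\Gamma,\Gamma]$ is finite, so there is a surjection $\alpha:\Gamma\to\mathbb Z^m$ with finite kernel.

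Form the bosonization $H=R\#k\Gamma$, a noetherian Hopf algebra. Filter it by assigning degree $i+\|\alpha(g)\|_1$ to $R_i\#g$. The filtration has finite-dimensional pieces and polynomial growth.

Choose central elements $z_1,\dots,z_m\in\Gamma$ that map to $\nu$ times the standard basis vectors. The subalgebra of $\operatorname{gr}H$ generated by $R$ and the symbols of the $z_i^{\pm1}$ is a quotient of an iterated skew polynomial ring over $R$, so it is noetherian. As a module over this subalgebra, $\operatorname{gr}H$ is generated by the symbols of the finitely many $g$ with $\|\alpha(g)\|_\infty<\nu$. By Theorem A, $H$ is AS-Gorenstein, say of dimension $d$.

Since $H$ is free over $R$ on both sides, $\operatorname{Ext}^i_R(M,R)$ is a summand of $\operatorname{Ext}^i_H(H\otimes_RM,H)$. So $R$ has finite injective dimension, and likewise on the right. By [CDX, Theorem 1.3], on both sides
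$$\operatorname{Ext}^i_H(k,H)\cong\operatorname{Ext}^{i-m}_R(k,R).$$
Hence $\operatorname{RHom}_R(k,R)\simeq k[-e]$ on both sides, where $e=d-m$.

Let $n\ge e$ be the injective dimension of $R$. It equals the graded injective dimension [Le, Lemma 3.3], so $\operatorname{Ext}^n_R(M,R)\ne0$ for some finitely generated graded module $M$. By the graded Nakayama lemma there is a nonzero morphism $\operatorname{RHom}_R(M,R)\to k[-n]$. Biduality turns it into a nonzero morphism $k[n-e]\to M$. This forces $n\le e$. ∎

## 6. Proof of Theorem C

We no longer assume (L).

### A density for modules

All limits in $L$ are taken along $\mathcal R$.

**Lemma 6.1.** *Let $J\subseteq H^m$ be a submodule generated by a finite-dimensional subspace $J_0$. Then*
$$\lim_L\frac{\dim B_LJ_0}{\gamma(L)}=\lim_L\frac{\dim(J\cap B_L^{\oplus m})}{\gamma(L)}=\sup_w\frac{\dim(J\cap B_w^{\oplus m})}{\gamma(w)}.$$

*Proof.* Increasing $L$ by a constant changes each of the first two numerators by $o(\gamma(L))$. Since $B_LJ_0\subseteq J\cap B_{L+v}^{\oplus m}$ for a fixed $v$, it suffices to show that the lower limit of the first ratio is at least the supremum.

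Fix $w$, and apply Proposition 2.3 to $H^{\mathrm{op}}$ and $W=B_w$. Multiplication embeds $A_0\otimes(J\cap B_w^{\oplus m})$ in $(B_{L+u'}J_0)^{\oplus q}$, where $u'$ is independent of $L$. As $\dim A_0\ge q\gamma(L)/\gamma(w)$, the result follows. ∎

For a finitely generated module $M$ with finite-dimensional generating subspace $M_0$, put
$$\rho(M)=\lim_L\frac{\dim B_LM_0}{\gamma(L)}.$$
Use a basis of $M_0$ to write $M=H^m/J$. The lemma shows that the limit exists and equals $m-\rho(J)$. It does not depend on $M_0$, because any other choice lies in some $B_vM_0$.

Suppose that $J'\subseteq J\subseteq H^m$. By the lemma, $B_LJ_0$ has codimension $o(\gamma(L))$ in $J\cap B_{L+v}^{\oplus m}$. Intersecting with $J'$ gives $\rho(J/J')=\rho(J)-\rho(J')$.

Define $\rho$ in the same way for right modules, and call a module *null* if $\rho=0$. We have the following properties, of which the last two come from the supremum formula.

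(i) $\rho$ is additive on short exact sequences.

(ii) A null one-sided ideal is zero.

(iii) For ideals $J'\subseteq J$, the left and right values of $\rho(J/J')$ agree.

Let $\mathfrak p$ be a prime ideal. The ring $H/\mathfrak p$ embeds in a finite direct sum of copies of any nonzero finitely generated torsionfree $H/\mathfrak p$-module. So such a module is null exactly when $H/\mathfrak p$ is null.

If $\mathfrak p$ properly contains a prime $\mathfrak p_0$, then it contains an element regular modulo $\mathfrak p_0$. By (i), $H/\mathfrak p$ is then null.

### Proof of part (1)

*The quotient ring exists and is artinian.* By Small's theorem [GW, Chapter 11], it suffices to show that an element $x$ that is regular modulo every minimal prime is regular.

By [GW, Chapter 8], there is a chain of ideals $0=J_0\subset\dots\subset J_b=H$ in which each factor is torsionfree over a prime factor ring of $H$ on each side. Consider $J_i/J_{i-1}$. If its right annihilator is a minimal prime, then right multiplication by $x$ is injective on it. Otherwise it is null on the right, and hence on the left by (iii).

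By (i), the left annihilator of $x$ is therefore null. By (ii), it is zero. The right annihilator vanishes by symmetry. So $H$ has an artinian classical quotient ring $Q$.

*No factor by a minimal prime is null.* The minimal primes of $H$ are the contractions of the maximal ideals $\mathfrak m$ of $Q$. Choose an idempotent $\omega\in Q$ that is $1$ modulo $\mathfrak m$ when $H/(\mathfrak m\cap H)$ is null, and $0$ modulo every other $\mathfrak m$.

Let $I/I'$ be a composition factor of the bimodule $Q$. Then $(I\cap H)/(I'\cap H)$ is nonzero and torsionfree over the corresponding prime factor ring on each side. By (iii), $\omega$ acts on $I/I'$ by the same scalar, $0$ or $1$, on both sides.

It follows that $\omega Q(1-\omega)=(1-\omega)Q\omega=0$, so $\omega$ is central. The ideal $\omega Q\cap H$ is null by (i), and hence zero by (ii). Thus $\omega=0$.

Consequently, every finitely generated null right module $M'$ satisfies $M'\otimes_HQ=0$. Otherwise the image of $M'$ in a simple quotient of $M'\otimes_HQ$ would be nonzero and torsionfree over a factor by a minimal prime, and so would not be null.

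*The ring $Q$ is self-injective.* Let $M$ be a finitely generated left module. Let $e\in\operatorname{Ext}^1_H(M,H)$ be represented by a cocycle that sends $V_1$ into $B_{t_0}$. Apply Proposition 3.2, with $n=1$, to a space of cocycles lifting $eB_L$. It gives
$$\dim eB_L\le O(1/r)\,\gamma(D(r)+t_0+L).$$
Letting $L\to\infty$ gives $\rho(eH)\le O(1/r)$. Letting $r\to\infty$ then gives $\rho(eH)=0$.

So the finitely generated right module $\operatorname{Ext}^1_H(M,H)$ is null, and
$$\operatorname{Ext}^1_Q(Q\otimes_HM,Q)\cong\operatorname{Ext}^1_H(M,H)\otimes_HQ=0.$$
Every finitely generated $Q$-module has the form $Q\otimes_HM$. Thus $Q$ is self-injective, and so quasi-Frobenius.

If $H$ has finite global dimension, so does $Q$. Then $Q$ is semisimple and $H$ is semiprime. ∎

### Proof of part (2)

*Flatness.* By passing to opposite and co-opposite Hopf algebras, it suffices to show that $H$ is flat as a left module over a right coideal subalgebra $K$. By the equational criterion, we must lift any relation $\sum a_ih_i=0$, with $a_i\in K$ and $h_i\in H$, to a free $K$-module mapping to $H$.

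Choose $\ell$ with all $h_i\in B_\ell$, and choose $0<\eta<1/(2\gamma(\ell))$. Let $U\subseteq K$ be a finite-dimensional right coideal containing $1$ and the $a_i$. By polynomial growth, there are consecutive powers $W'=U^j$ and $W=U^{j+1}$ with $\dim W'\ge(1-\eta)\dim W$.

Apply Proposition 2.3 to $W$, with $u\ge\ell$ and with $L$ chosen so that $\gamma(L+u)\le(1+\eta)\gamma(L)$. Then $W'A_0$ has codimension at most $2\eta q\gamma(L)$ in $B_{L+u}^{\oplus q}$. The requirement $B_\ell x\subseteq W'A_0$ therefore imposes fewer than $q\gamma(L)$ linear conditions on $x\in B_L^{\oplus q}$. Choose a nonzero solution $x$.

Let $s:WA_0\to W\otimes A_0$ be the inverse of multiplication. The diagonal $K$-module $(K\otimes A_0)\otimes H$ is free, by the first formula in (2). It maps $K$-linearly to $H^q\otimes H$ by multiplication in the first factor. The elements
$$z_i=s(h_{i(1)}x)\otimes h_{i(2)}$$
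map to $h_i(x\otimes1)$. Since $s(ay)=a\,s(y)$ for $a\in U$ and $y\in W'A_0$, we have
$$\sum a_iz_i=(s\otimes1)\Bigl(\sum a_ih_i(x\otimes1)\Bigr)=0.$$
By the second formula in (2), some $H$-linear map $H^q\otimes H\to H$ sends $x\otimes1$ to $1$. The composite map sends $z_i$ to $h_i$. This is the required lift.

*Faithful flatness.* The deduction from flatness is known (compare [MW]); we include it for completeness. Let $K$ be a Hopf subalgebra, and let $M$ be a right $K$-module with $M\otimes_KH=0$. There is an isomorphism
$$(M\otimes H)\otimes_KH\to(M\otimes_KH)\otimes H,\qquad (m\otimes y)\otimes h\mapsto(m\otimes h_{(1)})\otimes yh_{(2)},$$
with inverse $(m\otimes h)\otimes y\mapsto(m\otimes yS^{-1}(h_{(2)}))\otimes h_{(1)}$. Its source is therefore zero.

By flatness, $(M\otimes K)\otimes_KH=0$ as well. But the diagonal module $M\otimes K$ is free over $K$ of rank $\dim M$. Hence $M=0$. The other side follows by passing to $H^{\mathrm{op,cop}}$.

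Finally, faithful flatness embeds the lattices of one-sided ideals of $K$ in those of $H$. So $K$ is noetherian. ∎
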